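\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Lap}{\mathcal L}
\newcommand{\Cau}{\mathcal C}
\newcommand{\M}{\mathsf M}
\newcommand{\X}{\mathsf X}
\newcommand{\Lloc}{L^1_{\rm loc}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Boutroux curves and zeros of bi-orthogonal polynomials\\ for the 2-matrix model on arbitrary contours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the large $n$ limit of the bi-orthogonal polynomials of the 2-matrix model, for arbitrary complex polynomial potentials and arbitrary integration contours. The zeros converge, along the full sequence, to a measure carried by finitely many analytic arcs. Its Cauchy transform lives on an algebraic curve, and we prove that this curve has the Boutroux property. Nothing is assumed about reality, symmetry, genus or criticality. The limit is singled out by a Liouville theorem for families of subharmonic functions, which takes the place of the equilibrium problem.
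\end{abstract}

\tableofcontents

\section{Introduction}

Take complex polynomials $V_1,V_2$ of degrees $d_1+1$ and $d_2+1$, with $d_1d_2>1$, and the bilinear form
\begin{equation}\label{form}
\langle f,g\rangle=\int_\Gamma f(x)\,g(y)\,e^{-N(V_1(x)+V_2(y)+xy)}\,dx\,dy .
\end{equation}
Here $\Gamma$ is a linear combination of products of paths going to infinity. The hermitian 2-matrix model has $\Gamma=\R\times\R$. Other contours are needed when the potentials are unbounded below, as happens in quantum gravity and in Laplacian growth. The model is solved by the polynomials $p,q$ of degree at most $n$ such that
\begin{equation}\label{orth}
\langle p,y^k\rangle=\langle x^k,q\rangle=0,\qquad 0\le k<n .
\end{equation}

Bertola, Eynard and Harnad \cite{BEH1,BEH2} showed that these polynomials and their transforms satisfy differential systems with a common spectral curve $\Ecal_n$. Berg\`ere and Eynard \cite{BE} proved that, for every $\Gamma$, it is the curve of the loop equations. In our normalization,
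\begin{equation}\label{En}
\Ecal_n=(V_1'(x)+y)(V_2'(y)+x)-\frac nN+\frac1N\Big\langle{\rm Tr}\,\frac{V_1'(x)-V_1'(M_1)}{x-M_1}\,\frac{V_2'(y)-V_2'(M_2)}{y-M_2}\Big\rangle .
\end{equation}
The last term contains $d_1d_2-1$ unknown coefficients, and the large $n$ problem is to find their limit. The expected answer goes back to David \cite{Da}, and was developed in \cite{Ey,Be,BM}. The limit should be a \emph{Boutroux curve}, which means that all the periods of $y\,dx$ are purely imaginary, and the zeros of $p$ should accumulate on arcs determined by that curve.

For one matrix, this follows from the theory of Stahl and Gonchar--Rakhmanov \cite{St,GR}, together with the existence of S-curves \cite{KS,Be}. That theory rests on a scalar equilibrium problem, and its extension to higher rank is the old problem raised by Nuttall \cite{Nu} for Hermite--Pad\'e polynomials.

For two matrices, Boutroux curves are known to exist \cite{EO}, but their link with the polynomials has been established only in special cases. In the hermitian model, Guionnet \cite{Gu} proved that the eigenvalue distributions converge. Duits, Kuijlaars and Mo \cite{DKM} obtained the curve when $V_1$ is even and $V_2$ is an even quartic. They list non-even potentials and higher degrees as open problems \cite{DKM2}. On complex contours, the cubic and monomial normal matrix models were studied in \cite{BK,KT,BS,KL}. These results on the polynomials come from Riemann--Hilbert analysis, and each needs a contour geometry found for the case at hand. We know of no earlier result for general potentials and contours.

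We settle the general case here, without guessing any contour. We use that the linear relations between the transforms of $q$ do not depend on $n$, and that the growth of these transforms leaves no room for two different limits.

Several ingredients are borrowed. Counting the zeros of a Wronskian is classical in Hermite--Pad\'e theory \cite{Nu,MRS}. Subharmonic limits of logarithmic derivatives are used as in \cite{ES,BR}. The idea of reading a WKB limit as a family of ultrametric norms, that is, as a harmonic map to a building \cite{GS}, is taken from \cite{Pa,KNPS}. No theory of buildings is needed below.

\subsection{Plan}
\begin{itemize}
\item Section 2 introduces the contours, the transforms and their upper bounds.
\item Section 3 gives a differential equation whose coefficients have bounded degree.
\item Section 4 studies an arbitrary limit point and attaches an irreducible curve to it.
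\item Section 5 proves that there is only one limit point, and deduces the Boutroux property.
\item Section 6 applies this to the zeros and to the spectral curve.
\item Section 7 gives examples. Three technical lemmas are proved in the appendices.
\end{itemize}

\subsection{Main results}

The equations \eqref{orth} always have non-zero solutions. We do not assume that they are unique, nor that they have degree exactly $n$.

\begin{theorem}\label{main}
Fix $V_1,V_2$, a contour $\Gamma\ne0$ and $t>0$. There are an irreducible polynomial
\begin{equation}\label{curve}
\Ecal(x,y)=(V_1'(x)+y)(V_2'(y)+x)+P(x,y),\qquad \deg_xP<d_1,\quad \deg_yP<d_2,
\end{equation}
and compactly supported probability measures $\mu_1,\mu_2$ with the following properties.
\begin{enumerate}
\item Let $n\to\infty$ with $n/N\to t$, and let $p,q$ be any non-zero solutions of \eqref{orth} of degree at most $n$. Then, weakly,
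\[
\frac1n\sum_{p(x)=0}\delta_x\to\mu_1,\qquad \frac1n\sum_{q(y)=0}\delta_y\to\mu_2 .
\]
\item For every closed path on the normalization of the curve $\Ecal=0$,
\[
\boxed{\ \Re\oint y\,dx=0\ }
\]
\item The support of $\mu_1$ is a finite union of analytic arcs and their endpoints. Off the support, the function
\[
Y(x)=-V_1'(x)+t\int\frac{d\mu_1(x')}{x-x'}
\]
satisfies $\Ecal(x,Y(x))=0$. On the arcs, $t\,d\mu_1=|Y_+-Y_-|\,|dx|/2\pi$. The same holds for $\mu_2$ with $x$ and $y$ exchanged.
\end{enumerate}
\end{theorem}

We also prove the following.
\begin{itemize}
\item The Cauchy and Fourier--Laplace transforms of $q$ have $n$-th root asymptotics. These are given by the unique solution of a problem stated in terms of $V_1,V_2,\Gamma,t$ only (Theorem \ref{unique}). That solution determines $\Ecal$ and $\mu_1$.
\item The symbol of the differential equation satisfied by the transforms converges to $\Ecal$. So does $\Ecal_n$, along any subsequence on which the differential systems stay bounded (Theorem \ref{spec}).
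\item The limit is the same for almost all contours (Corollary \ref{generic}).
\end{itemize}

\section{Definitions and notations}

We write $\hbar=1/N$, $r=d_2+1$ and $\alpha=(d_2+1)/d_2$. The assumption $d_1d_2>1$ means that $\alpha<d_1+1$. The constants $c,C>0$ depend neither on $n$ nor on $x$. We normalize $q$ by $\max_{|y|\le1}|q|=1$, so that $|q(y)|\le\max(1,|y|)^n$.

\subsection{Contours}

Let $R_0,\dots,R_{d_1}$ be the rays from $0$ on which the leading term of $V_1$ is positive, numbered counterclockwise. Let $S_i$ be the sector between $R_i$ and $R_{i+1}$. Let $\tilde R_j$ be the rays for $V_2$, and let
\[
H=\Big\{\sum_jc_j\tilde R_j:\ \sum_jc_j=0\Big\},\qquad \dim H=d_2,
\]
be the space of contours in $y$. The general contour of \cite{BEH2,BE} is
\[
\Gamma=\sum_iR_i\times\Gamma_i,\qquad \Gamma_i\in H,\qquad \sum_i\Gamma_i=0 .
\]
It depends on $d_1d_2$ complex numbers, and at least one $\Gamma_i$ is non-zero.

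\subsection{Fourier--Laplace transforms}

For $\gamma\in H$ and a polynomial $g$, put
\[
\Lap_\gamma g(x)=\int_\gamma g(y)\,e^{-N(V_2(y)+xy)}\,dy .
\]
Differentiation and integration by parts give
\begin{equation}\label{rules}
\hbar\partial_x\Lap_\gamma g=\Lap_\gamma(-yg),\qquad x\,\Lap_\gamma g=\Lap_\gamma(\X g),\qquad \X g:=\hbar g'-V_2'g .
\end{equation}
The operator $\X$ raises degrees by exactly $d_2$. Hence each $g$ is, in a unique way, $\sum_{k<d_2}\pi_k^g(\X)y^k$, and
\begin{equation}\label{reduce}
\Lap_\gamma g=\sum_{k<d_2}\pi_k^g(x)\,\Lap_\gamma y^k,\qquad \deg\pi_k^g\le(\deg g)/d_2 .
\end{equation}

Let $y_1(x),\dots,y_{d_2}(x)$ be the roots of $V_2'(y)+x$, and set
\[
F_j(x)=V_2(y_j)+xy_j,\qquad F(x)=\sum_jF_j(x).
\]
Then $F$ is a polynomial and $F'=\sum_jy_j$. Let $\M(x):H\to\C^{d_2}$ be the map $\gamma\mapsto(\Lap_\gamma y^k(x))_{k<d_2}$. By \eqref{rules} and Liouville's formula,
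\begin{equation}\label{detM}
\det\M(x)=c_N\,e^{-NF(x)}
\end{equation}
for some constant $c_N$.

\subsection{Cauchy transforms}

For polynomials $f,g$ and $x\in S_i$, put
\[
\Cau_i[f,g](x)=\frac1{2\pi\mathrm i}\sum_k\int_{R_k}\frac{f(x')e^{-NV_1(x')}\Lap_{\Gamma_k}g(x')}{x'-x}\,dx' .
\]
The rays can be deformed, and their common origin can be moved because $\sum\Gamma_k=0$. So $\Cau_i[f,g]$ extends to an entire function, and
\begin{equation}\label{jump}
\Cau_i[f,g]-\Cau_{i-1}[f,g]=f\,e^{-NV_1}\Lap_{\Gamma_i}g .
\end{equation}
If $\langle x^lf,g\rangle=0$ for all $l<L$, then
\begin{equation}\label{decay}
\Cau_i[f,g](x)=x^{-L}\,\Cau_i[x^Lf,g](x)=O(x^{-L-1}).
\end{equation}
The last estimate is at fixed $N$, and it holds in a sector slightly larger than $S_i$.

\subsection{The space of transforms}

Let $\V=H\oplus\C\varepsilon_0$, of dimension $r$. Let $\ell$ be the linear form with kernel $H$ and $\ell(\varepsilon_0)=1$. Define $\varepsilon_i\in\V$ by $\varepsilon_i-\varepsilon_{i-1}=\Gamma_i$. By \eqref{jump}, there is a linear map $e\mapsto\phi_e$ from $\V$ to entire functions such that
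\[
\phi_\gamma=\Lap_\gamma q\quad(\gamma\in H),\qquad \phi_{\varepsilon_i}=e^{NV_1}\,\Cau_i[1,q].
\]
The functions $\phi_e$ depend on $n$. The space $\V$ and its marked vectors do not. We fix a hermitian norm on $\V$.

Call $x$ \emph{regular} if it lies on no ray $R_i$, the $y_j(x)$ are distinct, and the $F_j(x)$ have distinct imaginary parts. Regular points form an open set of full measure, which contains the far part of some sector.

At a regular point, let $b_j(x)\in H$ be the steepest descent path through $y_j(x)$, on which $V_2(y)+xy-F_j(x)$ is real and non-negative. These $d_2$ paths form a basis of $H$, with integer coefficients and locally constant in $x$. We complete it to a basis of $\V$ by $b_0(x)=\varepsilon_i$, where $x\in S_i$. Define
\begin{equation}\label{Theta}
\Theta_0=\Re V_1(x)-t\log|x|,\qquad \Theta_j=-\Re F_j(x)+\frac t{d_2}\log|x|\quad(j\ge1).
\end{equation}
The logarithms cancel in the sum: $\sum_{j\ge0}\Theta_j=\Re(V_1-F)$.

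\begin{lemma}\label{upper}
Let $|e|\le1$. Then $|\phi_e|\le e^{C_RN}$ on each disc $|x|\le R$. If $e\in H$, then $|\phi_e(x)|\le e^{CN(1+|x|^\alpha)}$ everywhere. For all large regular $x$ and $0\le j\le d_2$,
\[
\limsup_{n\to\infty}\ \hbar\log|\phi_{b_j(x)}(x)|\le\Theta_j(x)+C .
\]
\end{lemma}

\begin{proof}
For $e\in H$, use Young's inequality on $|xy|$. Since $\alpha<d_1+1$, the functions $e^{-NV_1}\Lap_{\Gamma_k}q$ are then bounded by $e^{N(C-c|x|^{d_1+1})}$ in narrow sectors around the rays $R_k$. Deforming the rays off the disc gives the first bound.

For $j=0$, use \eqref{decay} with $L=n$. Turning the rays slightly away from $x$ gives $|\Cau_i[x^n,q](x)|\le e^{CN}$ for $x\in S_i$, $|x|\ge1$.

For $j\ge1$, the limit is at most the supremum of $t\log^+|y|-\Re(V_2(y)+xy)$ along the path. Where $|y|\le K|x|^{1/d_2}$, this is at most $\Theta_j+C$. Elsewhere, if $K$ is large, the non-negative number $V_2(y)+xy-F_j$ is at least $c|y|^{d_2+1}$, and it absorbs the logarithm.
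\end{proof}

\section{The differential equation}

Put $D=r(d_1+1)$, and let $\Phi(x):\V\to\C^r$ be the map $e\mapsto\big((\hbar\partial_x)^m\phi_e(x)\big)_{0\le m<r}$.

\begin{lemma}\label{minors}
Let $(e_k)$ be a basis of $\V$. Each $r\times r$ minor of the matrix $\big((\hbar\partial_x)^m\phi_{e_k}\big)_{0\le m\le r,\,k}$ is $e^{N(V_1-F)}$ times a polynomial of degree at most $D$.
\end{lemma}

\begin{proof}
Take the basis formed by $\varepsilon_i$ and a basis of $H$. The minors do not depend on $i$. On $\overline{S_i}$, the first column is $e^{NV_1}O(|x|^{-n-1+rd_1})$ by \eqref{decay}. By \eqref{rules} and \eqref{reduce}, the other columns form the product of $\M$ with a polynomial matrix whose entries have degree at most $(n+r)/d_2$. By \eqref{detM}, a minor divided by $e^{N(V_1-F)}$ is therefore entire and $O(|x|^D)$.
\end{proof}

Thus, when $\det\Phi\not\equiv0$, the $\phi_e$ are exactly the solutions of an equation
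\begin{equation}\label{ode}
\sum_{m=0}^rA_m(x)\,(\hbar\partial_x)^m\phi=0,\qquad \deg A_m\le D,\qquad \det\Phi={\rm const}\cdot A_r\,e^{N(V_1-F)} .
\end{equation}
We scale the $A_m$ so that their largest coefficient has modulus $1$. The proof above also shows that $c_N\ne0$ in this case.

The polynomial $p$ is recovered from the inverse matrix. This is a form of the duality of \cite{BEH1,BE} which needs no assumption of normality.

\begin{lemma}\label{dual}
If $\det\Phi\not\equiv0$, there is a polynomial vector $\beta\ne0$ of degree at most $D$ such that
\[
p(x)\,e^{-NV_1(x)}=\ell\big(\Phi(x)^{-1}\beta(x)\big).
\]
\end{lemma}

\begin{proof}
The entire $\V$-valued function
\[
\xi=p\,e^{-NV_1}\varepsilon_i-\M^{-1}\big(\Cau_i[p,y^k]\big)_{k<d_2}
\]
does not depend on $i$, by \eqref{jump}. It satisfies $\ell(\xi)=pe^{-NV_1}$. Put $\beta=\Phi\xi$. Its components are
\[
\beta_m=p\,e^{-NV_1}(\hbar\partial_x)^m\phi_{\varepsilon_i}-\sum_k\pi_k^{(-y)^mq}\;\Cau_i[p,y^k].
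\]
We have $\langle x^lp,y^k\rangle=\langle p,\X^ly^k\rangle=0$ when $d_2l+k<n$. By \eqref{decay}, $\Cau_i[p,y^k]=O(|x|^{-n/d_2})$ on $\overline{S_i}$. So both terms are $O(|x|^D)$ there.
\end{proof}

\section{Limit points}

\subsection{Exponential sizes}

Fix a non-principal ultrafilter on the indices $n$. Until stated otherwise, limits are taken along it, and assertions hold for all $n$ in some set of the ultrafilter. This device lets all the bounded sequences converge at once.

A sequence $s$ of numbers or vectors is \emph{moderate} if $|s|\le e^{CN}$. We then write
\[
[s]=\lim\hbar\log|s|\in[-\infty,\infty),
\]
and call $s$ \emph{negligible} if $[s]=-\infty$.

A sequence $g$ of entire functions is moderate if it is so uniformly on each disc. By the compactness of subharmonic functions \cite[Theorem 4.1.9]{Ho}, there are two cases. Either $\hbar\log|g|$ converges in $\Lloc$ to a subharmonic function $[g]$. Or it tends to $-\infty$ locally uniformly, and we call $g$ negligible. In particular a moderate $g$ which is negligible on one disc is negligible.

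For a moderate sequence $f$ of vectors of $\V$ we put
\[
u_f=[\phi_f].
\]
Vectors of $\V$, seen as constant sequences, are called \emph{fixed}.

\begin{lemma}\label{nondeg}
If $f$ is moderate and not negligible, then $\phi_f$ is not negligible. If $e_1,\dots,e_r$ is a fixed basis, then none of the Wronskians $W_k=\det\big((\hbar\partial_x)^{m-1}\phi_{e_j}\big)_{1\le m,j\le k}$ is negligible.
\end{lemma}

\begin{lemma}\label{logder}
Let $g$ be moderate and not negligible. Then $\hbar g'/g\to2\partial[g]$ and, for $m\ge2$, $\hbar^m(\log g)^{(m)}\to0$, locally in measure.
\end{lemma}

The proofs are in Appendices \ref{appA} and \ref{appB}. Here $\partial=\frac12(\partial_{\Re x}-\mathrm i\,\partial_{{\rm Im}\,x})$.

By Lemma \ref{nondeg}, the equation \eqref{ode} exists, and
\[
w:=[\det\Phi]=\Re(V_1-F)+{\rm const}.
\]
Let $(e_k)$ be a fixed basis and $f=\sum c_ke_k$. Replacing $e_k$ by $f$ multiplies the Wronskian by $c_k$. By Lemma \ref{logder}, a Wronskian divided by the product of its functions is bounded in measure. Hence
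\begin{equation}\label{cramer}
[c_k]+w\le u_f+\sum_{j\ne k}u_{e_j}.
\end{equation}
This holds almost everywhere, and thus everywhere, both sides being subharmonic.

Apply \eqref{cramer} to the basis $(b_j(x))$, and use Lemma \ref{upper} and the value of $\sum\Theta_j$. For large regular $x$ and $f=\sum c_jb_j(x)$ we obtain, with $C$ independent of $f$,
\begin{equation}\label{orthinf}
\Big|\,u_f(x)-\max_j\big([c_j]+\Theta_j(x)\big)\Big|\le C .
\end{equation}

\subsection{The limit curve}

Let $a_m=\lim A_m$.

\begin{proposition}\label{roots}
We have $a_r\not\equiv0$. The equation $\sum_ma_m(x)(-y)^m=0$ has $r$ distinct algebraic roots $Y_0(x),\dots,Y_{d_2}(x)$. They are locally square integrable on $\C$, and at infinity
\begin{equation}\label{asym}
Y_0=-V_1'(x)+O(1/x),\qquad Y_j=y_j(x)+O(1/x)\quad(j\ge1).
\end{equation}
\end{proposition}

\begin{proof}
Take a fixed basis, and put $W_0=1$, $w_k=[W_k]$ and $g_k=\hbar\,(\log W_k/W_{k-1})'$. Frobenius' factorization of \eqref{ode} reads
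\[
\sum_m\frac{A_m}{A_r}(\hbar\partial_x)^m=(\hbar\partial_x-g_r)\cdots(\hbar\partial_x-g_1).
\]
By Lemma \ref{logder}, the coefficients converge in measure to those of $\prod_k\big(\lambda-2\partial(w_k-w_{k-1})\big)$. They are finite almost everywhere, so $a_r\not\equiv0$. The roots are, almost everywhere, the numbers $-2\partial(w_k-w_{k-1})$. Since $e_1$ is arbitrary, $-2\partial u_e$ is almost everywhere a root for each fixed $e\neq0$.

We have $W_k/W_{k-1}=(\hbar\partial_x-g_{k-1})\cdots(\hbar\partial_x-g_1)\phi_{e_k}$. So Lemma \ref{logder} gives $w_k-w_{k-1}\le u_{e_k}$ almost everywhere. Since $w_r=w$ is harmonic, each $w_k$ is locally bounded. A bounded subharmonic function has a locally square integrable gradient, and the roots inherit this property.

Finally take a far sector on which the basis $(b_j)$ is constant. There $u_{b_j}-\Theta_j$ is subharmonic, and it is bounded by \eqref{orthinf}. On a disc of centre $x$ and radius $c|x|$, its gradient thus has mean modulus $O(1/|x|)$. So there are points tending to infinity at which each of the $r$ numbers $-V_1'(x),y_1(x),\dots,y_{d_2}(x)$ is within $O(1/|x|)$ of a root. The mutual distances of these numbers tend to infinity, so the roots are distinct. Their Puiseux expansions then give \eqref{asym}.
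\end{proof}

Let $\Sigma$ be the finite set of zeros of $a_r$ and of the discriminant.

\begin{lemma}\label{wkb}
Let $x_0\notin\Sigma$ and $\eta>0$. There are a convex neighbourhood $\Omega$ of $x_0$, as small as we wish, and moderate vectors $f_0,\dots,f_{d_2}$ forming a basis, with the following properties. Moderate vectors have moderate coordinates in this basis, and on $\Omega$
\begin{equation}\label{wkbeq}
\Phi(x)f_j=T(x)\big(\mathbf e_j+O(\eta)\big)\,e^{N\Lambda_j(x)} .
\end{equation}
Here $T=((-Y_j)^m)_{m,j}$, the $\mathbf e_j$ are the standard basis vectors, and $\Re\Lambda_j$ converges uniformly to $h_j=-\Re\int_{x_0}^xY_j\,dx$.
\end{lemma}

The proof is in Appendix \ref{appC}. The first row of $T$ consists of ones, and two different $h_j$ never differ by a constant. Taking $\eta$ small, we get on $\Omega$
\begin{equation}\label{split}
u_f=\max_j\big([c_j]+h_j\big)\qquad\text{for } f=\sum_jc_jf_j .
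\end{equation}
Indeed this is clear where a single term is largest, which is almost everywhere, and both sides are subharmonic.

\subsection{The dual function}

For $x\notin\Sigma$ define $U(x)=\sup_f\big([\ell(f)]-u_f(x)\big)$, over moderate non-negligible $f$. By \eqref{split},
\begin{equation}\label{Uloc}
U=\max_j\big([\ell(f_j)]-h_j\big)\qquad\text{on }\Omega .
\end{equation}

\begin{proposition}\label{pot}
There is a compactly supported probability measure $\mu_1$ without atoms such that
\[
U(x)+\Re V_1(x)=t\int\log|x-x'|\,d\mu_1(x')+{\rm const}.
\]
At infinity, $Y_0=-V_1'+t/x+O(x^{-2})$. The curve with branches $Y_0,\dots,Y_{d_2}$ is irreducible.
\end{proposition}

\begin{proof}
Put $G=U+\Re V_1$. It is continuous and subharmonic off $\Sigma$. It is locally bounded on $\C$, from above by \eqref{cramer} and from below because $U\ge-u_{\varepsilon_0}$. So it extends to a subharmonic function whose Riesz measure has no atoms. The coordinate of $f$ along $b_0(x)$ is $\ell(f)$, so \eqref{orthinf} gives
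\begin{equation}\label{Ginf}
G=t\log|x|+O(1)\qquad(x\to\infty).
\end{equation}

Suppose that a term with $j\ge1$ attains the maximum in \eqref{Uloc} at a far point $x_1$. Follow the unit segment from $x_1$ in the direction of the gradient of $\Re V_1$ at $x_1$. By \eqref{asym}, the functions $\Re V_1-h_j$ with $j\ge1$ have slope at least $c|x_1|^{d_1}$ along it, while $\Re V_1-h_0$ has slope $O(1/|x_1|)$. The slope of a finite maximum of analytic functions can only jump upwards. So $G$ has slope at least $c|x_1|^{d_1}$ on the whole segment, which contradicts \eqref{Ginf}.

Hence $G$ is harmonic near infinity, with $2\partial G=V_1'+Y_0$. Together with \eqref{Ginf}, this proves the first two statements.

By \eqref{asym}, a loop around infinity permutes $Y_1,\dots,Y_{d_2}$ cyclically. If the curve were reducible, $Y_0$ would be rational. Being locally square integrable, it would be a polynomial. This is impossible because of the term $t/x$.
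\end{proof}

\section{Uniqueness of the limit}

\subsection{A Liouville theorem}

\begin{definition}\label{adm}
An \emph{admissible family} is a collection $(v_e)_{e\in\V\setminus0}$ of subharmonic functions on $\C$, all finite and continuous outside a common finite set, such that:
\begin{enumerate}
\item $v_{ce}=v_e$ for $c\in\C^*$, and $v_{e+e'}\le\max(v_e,v_{e'})$;
\item $v_{b_j(x)}(x)\le\Theta_j(x)+C$ for all large regular $x$ and $0\le j\le d_2$.
\end{enumerate}
\end{definition}

This definition involves only $V_1,V_2,\Gamma$ and $t$. By Lemma \ref{upper} and \eqref{split}, the $u_e$ with $e$ fixed form an admissible family.

\begin{theorem}\label{unique}
There is exactly one admissible family $(u_e)$, up to adding the same constant to all its members. There are real numbers $c_n$ such that, along the full sequence and for every $e\ne0$,
\[
\frac1N\log|\phi_e|-c_n\ \longrightarrow\ u_e\qquad\text{in }\Lloc(\C).
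\]
\end{theorem}

\begin{proof}
Let $v$ be any admissible family. Enlarge $\Sigma$ so that it contains the exceptional set of $v$.

\emph{Step 1: extension of $v$ to moderate vectors.} Fix $x\notin\Sigma$. The sets $\{e:v_e(x)\le s\}\cup\{0\}$ are nested subspaces. So there is a basis $(e'_k)$ of $\V$ such that $v_e(x)$ is the largest of the $v_{e'_k}(x)$ over those $e'_k$ which occur in $e$. For a moderate $f=\sum c_ke'_k$, put
\[
\hat v_f(x)=\max_k\big([c_k]+v_{e'_k}(x)\big).
\]
Then $\hat v_{cf}=[c]+\hat v_f$. Also $\hat v_{f+f'}\le\max(\hat v_f,\hat v_{f'})$, with equality when the two values differ. On fixed vectors $\hat v=v$.

We claim that $\hat v_f$ is subharmonic. We can write $f=\sum_is_ie_i$ with fixed vectors $e_i$ and non-zero moderate scalars $s_i$ such that $s_{i+1}/s_i\to0$. To see this, take $e_1=\lim f/|f|$, subtract from $f$ its orthogonal projection on $e_1$, and repeat until the remainder vanishes. For fixed numbers $\kappa_i$, the sum $\sum\kappa_is_i$ is equivalent to its first non-zero term. Thus $[\sum\kappa_is_i]=\max_{\kappa_i\ne0}[s_i]$. Expanding each $e_i$ in the basis $(e'_k)$, we find
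\begin{equation}\label{vhat}
\hat v_f(x)=\max_i\big([s_i]+v_{e_i}(x)\big).
\end{equation}
Neither $s_i$ nor $e_i$ depends on $x$. So for non-negligible $f$, the function $\hat v_f$ is subharmonic, and continuous off $\Sigma$.

\emph{Step 2: the distance from $\hat v$ to $u$ is constant.} For $x\notin\Sigma$ put
\[
\delta(x)=\sup_f\big(\hat v_f(x)-u_f(x)\big),
\]
over moderate non-negligible $f$. On a neighbourhood $\Omega$ as in Lemma \ref{wkb}, equation \eqref{split} and the ultrametric inequality give
\[
\delta=\max_j\big(\hat v_{f_j}-h_j\big).
\]
Since the $h_j$ are harmonic, $\delta$ is continuous and subharmonic off $\Sigma$.

For a fixed basis $(e_k)$, inequality \eqref{cramer} gives $\delta\le\max_k\big(v_{e_k}+\sum_{j\ne k}u_{e_j}\big)-w$. So $\delta$ is bounded above on bounded sets. It is bounded above near infinity by \eqref{orthinf} and the second condition of Definition \ref{adm}. Thus $\delta$ extends to a subharmonic function on $\C$ which is bounded above. It is therefore a constant.

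\emph{Step 3: the constant is attained on every branch.} On $\Omega$, each function $\hat v_{f_j}-h_j-\delta$ is subharmonic and non-positive. So it is either negative everywhere or identically zero. In the second case we call the branch $Y_j$ \emph{full}. At least one branch is full.

Let $\Omega'$ overlap $\Omega$, with basis $(f'_k)$ and functions $h'_k$, numbered so that the branches agree on $\Omega\cap\Omega'$. Suppose $Y_j$ is full on $\Omega$, and write $f_j=\sum c_kf'_k$. On the overlap, $h_j=\max_k([c_k]+h'_k)$. Comparing gradients, there is a point at which this maximum is attained for $k=j$ only. At that point,
\[
h_j+\delta=\hat v_{f_j}\le\max_k\big([c_k]+\hat v_{f'_k}\big),
\]
and the terms with $k\ne j$ are at most $[c_k]+h'_k+\delta<h_j+\delta$. Hence $\hat v_{f'_j}\ge h'_j+\delta$ there, and $Y_j$ is full on $\Omega'$.

Fullness is thus preserved by analytic continuation. The curve is irreducible, so every branch is full.

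\emph{Step 4: conclusion.} Let $f=\sum c_jf_j$. On a dense subset of $\Omega$, the finite numbers among $[c_j]+\hat v_{f_j}=[c_j]+h_j+\delta$ are distinct. There $\hat v_f$ equals their maximum. By continuity,
\begin{equation}\label{descent}
\hat v_f=u_f+\delta\qquad\text{for every moderate }f .
\end{equation}
For fixed $e$ this gives $v_e=u_e+\delta$, which is the uniqueness.

Now take for $c_n$ the mean of $\hbar\log|\phi_{\varepsilon_0}|$ over the unit disc, and normalize $u$ so that $u_{\varepsilon_0}$ has mean zero there. The limit of $\hbar\log|\phi_e|-c_n$ is then the same along every ultrafilter. So the full sequence converges.
\end{proof}

\subsection{The Boutroux property}

\begin{proposition}\label{boutroux}
On the part of the curve lying over $\C\setminus\Sigma$ there is a single-valued function $h$ with $dh=-\Re(y\,dx)$. Near each point of $\C\setminus\Sigma$ there is a fixed basis $(e_j)$ such that
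\begin{equation}\label{fixedsplit}
u_{e_j}(x)=h(x,Y_j(x)),\qquad u_{\sum c_je_j}=\max_j\big([c_j]+u_{e_j}\big)
\end{equation}
for all moderate $c_j$. Moreover $U=-\min_{e\notin H}u_e$.
\end{proposition}

\begin{proof}
Apply \eqref{descent} to the family $v=u$, for which $\delta=0$. With \eqref{vhat}, it gives on $\Omega$
\[
h_j=u_{f_j}=\max_i\big([s_i]+u_{e_i}\big)
\]
for some fixed vectors $e_i$. One of the terms equals $h_j$ at the point $x_0$. By the maximum principle it equals $h_j$ on all of $\Omega$.

So for each $j$ there is a fixed vector, which we rename $e_j$, such that $u_{e_j}-h_j$ is constant. These functions have distinct gradients. The second formula of \eqref{fixedsplit} follows as in Step 4 above. It shows in particular that the $e_j$ are independent.

Let $e$ be any fixed vector such that $2\partial u_e=-Y_j$ on an open subset of $\Omega$. Its coordinates are fixed numbers, so each $[c_k]$ is $0$ or $-\infty$. Hence $u_e=u_{e_j}$ on that subset, \emph{with no additive constant}. The value $u_{e_j}(x)$ therefore depends only on the point $(x,Y_j(x))$ of the curve. This defines $h$.

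Finally, \eqref{fixedsplit} gives $U=\max\{-u_{e_j}:\ell(e_j)\ne0\}=-\min_{e\notin H}u_e$.
\end{proof}

The branches are the gradients of the $u_e$, and $\mu_1$ is determined by $U$. So, by Theorem \ref{unique}, neither the curve nor $\mu_1$ depends on the ultrafilter or on the choice of $q$.

\section{Application: zeros and spectral curve}

\subsection{Convergence of the zeros}

Scale $p$ so that the largest coefficient of the vector $\beta$ of Lemma \ref{dual} has modulus $1$. Let $\beta_\infty\ne0$ be the limit of $\beta$.

By Lagrange's interpolation formula, the component $(T^{-1}\beta_\infty)_j$ is a rational function of $(x,Y_j(x))$, the same for all $j$. It is not identically zero on the curve, which is irreducible. So outside a finite set none of these components vanishes.

Apply Lemma \ref{wkb} at such a point, with $\eta$ and $\Omega$ small enough. Lemma \ref{dual} becomes
\[
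p\,e^{-NV_1}=\sum_j\ell(f_j)\,\theta_j(x)\,e^{-N\Lambda_j(x)},\qquad c\le|\theta_j|\le C\ \text{ on }\Omega .
\]
By \eqref{Uloc}, $\hbar\log|p|\to U+\Re V_1$ wherever a single term is largest, and so almost everywhere.

The polynomial $p$ has degree at most $n$ and is moderate on one disc. So it is moderate on every disc, and the convergence holds in $\Lloc$. Take Laplacians and use Proposition \ref{pot}: the measures $\frac1n\sum_{p(x)=0}\delta_x$ converge vaguely to $\mu_1$. Their masses are at most $1$, so they converge weakly. The limit is the same for all ultrafilters, so the full sequence converges.

Exchanging $x$ and $y$ gives $\mu_2$. This proves part 1 of Theorem \ref{main}.

\subsection{The equation of the curve}

We first show that the $Y_j$ have no finite poles. By \eqref{rules}, equation \eqref{ode} for the $\phi_\gamma$ says that $\Lap_\gamma g=0$ for all $\gamma$, where $g=\sum_mA_m(\X)(-y)^mq$. Since $\M$ is invertible, \eqref{reduce} gives $g=0$. That is,
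\[
\sum_mA_m(\hbar\partial_y)\big((-y)^m\,q\,e^{-NV_2}\big)=0 .
\]
Divide by $qe^{-NV_2}$ and use Lemma \ref{logder}. For large $y$ we obtain
\[
\sum_ma_m(X(y))(-y)^m=0,\qquad X(y)=-V_2'(y)+t\int\frac{d\mu_2(y')}{y-y'} .
\]
The function $X$ is not constant, so $(X(y),y)$ lies on our curve. By Proposition \ref{pot} with $x$ and $y$ exchanged, it also lies on the irreducible curve built from $p$. The two curves therefore coincide. On the second one, $x\to\infty$ whenever $y\to\infty$, by the analogue of \eqref{asym}. So the $Y_j$ are bounded on bounded sets.

Let $\sigma$ be the leading coefficient of $V_2'$. It follows that
\[
\Ecal(x,y):=\sigma\prod_{j=0}^{d_2}\big(y-Y_j(x)\big)
\]
is a polynomial, and it is irreducible. Compare it with
\[
(V_1'(x)+y)(V_2'(y)+x)=\sigma\,(y+V_1'(x))\prod_{j\ge1}(y-y_j(x)).
\]
By \eqref{asym}, the coefficient of $y^{d_2}$ in the difference is $O(1/x)$, hence zero. The lower coefficients are $O(|x|^{d_1-1/d_2})$. This is \eqref{curve}.

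The form $y\,dx$ is now holomorphic on the normalization. Any closed path can be moved off the points lying over $\Sigma$. So Proposition \ref{boutroux} gives part 2 of Theorem \ref{main}, and $h$ extends to a harmonic function on the normalization.

\subsection{The support}

Let $Z$ be the union of $\Sigma$ and of the set of $x$ such that $h$ takes the same value at two points above $x$. Near any $x_0$, substitute $x=x_0+s^k$ with $k$ chosen to remove the branching. The differences of the branches of $h$ become non-constant harmonic functions of $s$. So, in a compact set, $Z$ is contained in a finite graph with analytic edges.

Off $Z$, formula \eqref{fixedsplit} shows that $U$ coincides locally with a single branch of $-h$. So $U$ is harmonic there, and $Y=2\partial U$ is a root of $\Ecal$. Along an edge, either the same branch is used on both sides and there is no mass, or two branches $Y_\pm$ meet. In the second case $U$ is continuous, so $(Y_+-Y_-)dx$ is imaginary along the edge, and the normal derivative of $U$ jumps by $|Y_+-Y_-|$. Since $\mu_1$ has no atoms, this proves part 3. Theorem \ref{main} is proved. \qed

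\subsection{The spectral curve at finite $n$}

Suppose that the bi-orthogonal polynomials $q_m$ exist. Let $\hat\Phi_n$ be the window of \cite{BE}. Its rows, indexed by $n-1\le m\le n+d_2-1$, are constant multiples of the transforms of $q_m$. In \cite{BE}, the curve \eqref{En} is
\[
\Ecal_n=\sigma\det\big(y-\hat{\mathcal D}_n(x)\big),\qquad \hat{\mathcal D}_n=-\hbar\,\hat\Phi_n'\,\hat\Phi_n^{-1}.
\]

\begin{theorem}\label{spec}
Along the full sequence, the coefficients of $\sum_m(A_m/A_r)(-y)^m$ converge locally in measure to those of $(-1)^r\Ecal(x,y)/\sigma$. Along any subsequence on which $\hat{\mathcal D}_n$ is defined and locally bounded, $\Ecal_n\to\Ecal$.
\end{theorem}

\begin{proof}
The first statement holds along every ultrafilter, by the proof of Proposition \ref{roots}.

For the second, let $z$ be the column of $\hat\Phi_n$ given by a contour $\gamma\in H$. Apply Theorem \ref{unique} and Lemma \ref{logder} to each $q_m$. All the ratios $\hbar z_m'/z_m$ converge in measure to $2\partial u_\gamma$, which equals $-Y_j$ for some $j$ on some open set. There $(\hat{\mathcal D}_n-Y_j)z=o(|z|)$ in measure. So every limit of $\Ecal_n$ vanishes on an open piece of the curve, hence on all of it. It has the same degree and leading coefficient in $y$ as $\Ecal$, so it is $\Ecal$.
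\end{proof}

Some restriction is needed in the second statement, because $\Ecal_n$ has poles at the zeros of the partition function.

\section{Examples}

\subsection{Generic contours}

\begin{corollary}\label{generic}
For given $V_1,V_2,t$, the limits $\Ecal,\mu_1,\mu_2$ are the same for Lebesgue almost every $\Gamma$.
\end{corollary}

\begin{proof}
For almost every $\Gamma$, its $d_1d_2$ coordinates in an integer basis are algebraically independent over $\mathbb Q$. Two such contours $\Gamma,\Gamma'$ are related by a field automorphism $\tau$ of $\C$. Let $\tau$ act on the coordinates of $\V$. It preserves $H$, fixes the integer vectors $b_j(x)$ for $j\ge1$, and sends $\varepsilon_i$ to $\varepsilon_i'$. So if $(u_e)$ is admissible for $\Gamma$, then $(u_{\tau^{-1}e})$ is admissible for $\Gamma'$. Conclude by Theorem \ref{unique} and Proposition \ref{boutroux}, and by symmetry for $\mu_2$.
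\end{proof}

\subsection{One matrix}

Take $V_2=y^2/2$. Then $p$ is an ordinary orthogonal polynomial for the weight $e^{-N(V_1-x^2/2)}$ on a combination of rays, and we recover the convergence of zeros of \cite{GR,KS}.

Here $\dim\V=2$, and the $\varepsilon_i$ are points of an affine line. In dimension 2, the first condition of Definition \ref{adm} is invariant under every permutation of the lines of $\V$. So the limit depends on the contour only through the list of those $\varepsilon_i$ which coincide.

\subsection{Laplacian growth}

Bleher and Kuijlaars \cite{BK} regularize the normal matrix model with a polynomial potential $V$ by forms of the type \eqref{form}. They have $V_1=-V$ and $V_2=-\bar V$, and $t$ is the time of the growth process.

Theorem \ref{main} applies to every $V$ of degree at least $3$, every non-zero form of this type and every $t>0$. In particular the zeros still converge, and the curve is still a Boutroux curve, after the domain has formed a cusp. The Boutroux condition was proposed in \cite{LTW} as the rule for continuing the growth past the cusp, and the cubic case was analysed in \cite{KT}.

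\section{Conclusion}

For all potentials and contours, the bi-orthogonal polynomials have a large $n$ limit, and it is governed by a Boutroux curve. The contour selects the curve through the position of the vectors $\varepsilon_i$ relative to the steepest descent paths.

Our results are at exponential order. We have not proved strong asymptotics with theta functions, nor the convergence of the free energy. For the latter one must control the indices $n$ at which the partition function is abnormally small. Theorem \ref{main} provides the curve and the arcs from which such an analysis would start.

The proof of Theorem \ref{unique} uses little about the model: Stokes data independent of $n$, upper bounds which add up to the determinant, and an irreducible limit curve. It would be interesting to apply it to chains of matrices and to other isomonodromic families.

\appendix

\section{Proof of Lemma \ref{nondeg}}\label{appA}

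We may divide $f$ by $|f|$.

\emph{Case $f\in H$.} Write $f=\sum c_j\tilde R_j$ with $\max|c_j|\ge c$, and suppose that $\phi_f$ is negligible. By Cauchy's estimates on the unit circle, the moments
\[
m_l=\int_fy^lq\,e^{-NV_2}\,dy=(-\hbar\partial_x)^l\phi_f(0)
\]
are negligible, uniformly for $l\le\lambda N$, for each fixed $\lambda$.

Consider $\chi(y)=\int_fq(y')e^{-NV_2(y')}dy'/(y-y')$ in the sector between two consecutive rays. It extends from there to a moderate entire function. With $L=\lfloor\lambda N\rfloor$,
\[
\chi(y)=\sum_{l<L}\frac{m_l}{y^{l+1}}+\int_f\Big(\frac{y'}y\Big)^L\frac{q(y')e^{-NV_2(y')}}{y-y'}\,dy' .
\]
On the rays, $|q(y')e^{-NV_2(y')}|\le e^{N(C-c|y'|^r)}$. So inside the sector
\[
[\chi](y)\le C+\sup_{s>0}\big(\lambda\log(s/|y|)-cs^r\big).
\]
The choice $\lambda=cr(|y|/2)^r$ gives $[\chi](y)\le C-c'|y|^r$.

The sector has opening $2\pi/r$. Choose $\nu$ with $r/2<\nu<r$, and rotate so that the bisector is the positive axis. For each $K>0$, the subharmonic function $[\chi]+K\Re y^\nu$ is bounded above on $|\arg y|\le\pi/2\nu$. It is at most $C$ on the boundary, hence inside, by Phragm\'en--Lindel\"of. Letting $K\to\infty$ shows that $\chi$ is negligible.

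This holds in every sector. So the jumps $c_jq\,e^{-NV_2}$ are negligible, which contradicts the normalization of $q$.

\emph{General case.} Suppose that $\phi_f$ is negligible. If $\ell(f)$ is negligible, the component of $f$ in $H$ contradicts the first case. Otherwise divide by $\ell(f)$, and write $f=\varepsilon_i+\gamma_i$ with $\gamma_i\in H$ moderate. Since $\gamma_{i-1}-\gamma_i=\Gamma_i$ and $\Gamma\ne0$, some $\gamma_i$ is not negligible. For this $i$, the first case gives $u_{\gamma_i}\not\equiv-\infty$.

By Lemma \ref{upper}, $u_{\gamma_i}\le C(1+|x|^\alpha)$ everywhere. Moreover $u_{\gamma_i}=u_{\varepsilon_i}\le\Re V_1+C$ on the far part of $S_i$. In a subsector of $S_i$ we have $\Re V_1\le-c|x|^{d_1+1}$. Since $\alpha<d_1+1$, the means of $u_{\gamma_i}$ over large circles tend to $-\infty$. But these means increase with the radius, a contradiction.

\emph{Wronskians.} We know that $W_1$ is not negligible. Suppose that $W_k$ is negligible and $W_{k-1}$ is not. By Cartan's minimum modulus theorem \cite[Lecture 11]{Le}, there is a circle, of radius between $1$ and $2$, on which $|W_{k-1}|\ge e^{-CN}$.

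Let $J$ be the matrix whose determinant is $W_{k-1}$. On the circle, define $\mathbf c(x)\in\C^{k-1}$ by
\[
J\mathbf c=\big((\hbar\partial_x)^m\phi_{e_k}\big)_{0\le m\le k-2}.
\]
Differentiating gives $\hbar J\mathbf c'=(0,\dots,0,W_k/W_{k-1})^t$. So $\mathbf c$ is moderate, and $\mathbf c'$ is negligible, uniformly on the circle.

Fix a point $x_1$ of the circle and put $f=e_k-\sum_{j<k}\mathbf c_j(x_1)e_j$. This vector is moderate and not negligible. Yet $\phi_f=\sum_{j<k}(\mathbf c_j(x)-\mathbf c_j(x_1))\phi_{e_j}$ is negligible on the circle, and so in the unit disc. This contradicts the first part. \qed

\section{Proof of Lemma \ref{logder}}\label{appB}

When subharmonic functions converge in $\Lloc$, so do their gradients. This is the case $m=1$.

In a given disc, $g$ has $O(N)$ zeros $\zeta$. On a smaller disc, the Poisson--Jensen formula gives
\[
|(\log g)^{(m)}(x)|\le C\sum_\zeta|x-\zeta|^{-m}+CN .
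\]
For $m\ge2$ take $s=3/(2m)<1$. The function $u\mapsto u^s$ is subadditive, and $|x|^{-3/2}$ is locally integrable. So the integral of $|\hbar^m(\log g)^{(m)}|^s$ over the smaller disc is $O(N^{-3/2}\cdot N)$, which tends to $0$. \qed

\section{Proof of Lemma \ref{wkb}}\label{appC}

This is the classical construction of WKB solutions away from turning points. Near $x_0$, the coefficients $A_m/A_r$ converge uniformly. The roots $\lambda_j$ of $\sum A_m\lambda^m$ are therefore holomorphic and converge to $-Y_j$. Let $T_n\to T$ be their Vandermonde matrix, and put $\Lambda_j=\int_{x_0}^x\lambda_j$. Writing the vector of derivatives of a solution as $T_nz$ turns \eqref{ode} into
\[
z'=\big(N\,{\rm diag}(\lambda_j)+B\big)z,\qquad B=-T_n^{-1}T_n',
\]
and $B$ is uniformly bounded near $x_0$.

Choose a direction $e^{\mathrm i\theta}$ with $\Re\big(e^{\mathrm i\theta}(Y_i-Y_j)(x_0)\big)\ne0$ for all $i\ne j$. Let $\Omega$ be a small thin rhombus centred at $x_0$, with its long diagonal in this direction. For each pair $(i,j)$, one of the two acute vertices, say $x_{ij}$, has the property that $\Re(\Lambda_i-\Lambda_j)$ is non-increasing along every segment from $x_{ij}$ into $\Omega$. For fixed $j$, consider the equations
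\[
\zeta_i(x)=\delta_{ij}+\int_{x_{ij}}^x\exp\Big(N\int_s^x(\lambda_i-\lambda_j)\Big)\,(B\zeta)_i(s)\,ds .
\]
The exponential has modulus at most $1$. So, on bounded holomorphic functions on $\Omega$, the integral operator has norm $O({\rm diam}\,\Omega)$ uniformly in $n$. For small $\Omega$ there is a solution $\zeta=\mathbf e_j+O(\eta)$, and $z=\zeta e^{N\Lambda_j}$ solves the system. It corresponds to a vector $f_j\in\V$, and \eqref{wkbeq} follows.

Finally $\Phi(x_0)$ is moderate. So is its inverse, because $a_r(x_0)\ne0$ and $\det\Phi$ is not negligible. By \eqref{wkbeq} at $x_0$, the change of basis from a fixed basis to $(f_j)$ is moderate, and so is its inverse. \qed

\end{document}
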